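# Isogenies between pure $t$-motives of bounded height

Claude

*Autonomous unpublished manuscript*

**Abstract**

The known isogeny estimates for Drinfeld modules depend on the height and on the degree of a field of definition. We prove that a bound exists in terms of the height alone. More generally, the morphisms between two pure Anderson $t$-motives of bounded size and height over the algebraic closure of $\mathbb F_q(\theta)$ are generated in bounded degree. It follows that a geometric isogeny class contains only finitely many such motives, and that they have only finitely many endomorphism rings. The main step is to show that, in a pure family, the fibres of bounded height with extra Tate classes are not Zariski dense.

## Contents

1. Introduction
2. Preliminaries
3. Regular vectors in Tate modules
4. Families of $t$-motives
5. A particular case: Drinfeld modules

# 1 Introduction

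## 1.1 The problem

Let $k=\mathbb F_q(\theta)$ and let $\bar k$ be an algebraic closure. Suppose that two Drinfeld $\mathbb F_q[t]$-modules over $\bar k$ are isogenous. How large is the smallest isogeny between them? David and Denis [4], following the work of Masser and Wüstholz on abelian varieties [11], bound its degree polynomially in the height and in the degree of a field of definition. If only the height is bounded, the modules in question form a Zariski dense subset of the moduli space, and this estimate gives no bound. We show that there is one.

A Drinfeld module $\phi$ of rank $r$ over $\bar k$ has a model
$$\phi_t=\theta+g_1\tau+\dots+g_{r-1}\tau^{r-1}+\tau^r,$$
in which the $g_i$ are unique up to roots of unity. Let $h(\phi)$ be the absolute Weil height of $(g_1,\dots,g_{r-1})$. We prove the following (Theorem 5.1).

**Theorem 1.1.** *For all $q$, $r$ and $B$, there is a constant $c$ such that any two isogenous Drinfeld modules over $\bar k$, of rank $r$ and height at most $B$, are related by an isogeny of degree at most $c$.*

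We know of no earlier result of this kind, even in rank two. The proof works for all pure $t$-motives, and it gives the function field form of a conjecture of Mocz on heights in isogeny classes. The closest earlier results are these:

- Over a fixed global function field, Taguchi [17] proved that an isogeny class of Drinfeld modules is finite, and Pink [13] proved it for semisimple $A$-motives. Breuer, Pazuki and Razafinjatovo [3] bounded the change of height under an isogeny of Drinfeld modules.

- Mocz conjectured that the isogeny class of an abelian variety over $\overline{\mathbb Q}$ has finitely many members of bounded Faltings height, and she studied the CM case in [12]. Kisin and Mocz [8] proved the conjecture assuming the Mumford–Tate conjecture.

- Lin [10] proved a finiteness property for heights in the isogeny class of a motive over a number field, assuming the adelic Mumford–Tate conjecture.

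Each of these finiteness theorems concerns a single isogeny class. Our results are unconditional, and they are uniform when both the field and the isogeny class vary.

## 1.2 The results

Put $A=\mathbb F_q[t]$ and $z=t-\theta$. A $t$-motive $M$ over a field $L\supset k$ is given by a matrix $\Phi\in \mathrm{GL}_r(L[t,1/z])$. Its *Tate classes* are the vectors $m\in \bar L[t]^r$ with $m=\Phi\,\sigma(m)$, where $\sigma$ raises coefficients to the $q$-th power. They form an $A$-module $M^\tau$. Section 2 recalls these notions, together with purity and the $t$-adic Tate module $V(M)$.

In section 3, we expand vectors of $V(M)$ around $t=\theta$, at places where $|\theta|<1$. We call $u$ *regular* if $\sigma(u)$ has no pole there. This is a condition of Hodge–Tate type, and Tate classes satisfy it. Theorem 3.5 gives a converse: for a pure motive of weight $0$ over a finitely generated field, a vector which is regular at enough places is a combination of Tate classes.

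In section 4, we consider families. Following Tate's compactness argument [19], we take a limit of Tate classes of special fibres in the Tate module of the generic fibre. If the limit were not regular, it would give a sequence of covers of the base whose heights tend to infinity. The principle that a condition of Hodge–Tate type controls the growth of heights is also the one behind [8]. Zhang's inequality [20] then contradicts the bound on the heights of the special fibres. We obtain (Theorem 4.3):

**Theorem 1.2.** *Let $M$ be a family of $t$-motives over an irreducible affine variety $X/\bar k$, whose generic fibre $M_\eta$ is pure of weight $0$. For every $B$, the set*
$$\{x\in X(\bar k)\ :\ h(x)\le B,\ \operatorname{rank}M_x^\tau>\operatorname{rank}M_\eta^\tau\}$$
*is not Zariski dense in $X$.*

Let $\mathcal P(r,e,B)$ be the class of pure $t$-motives over $\bar k$ of rank at most $r$ which have a matrix $\Phi=z^{-e}P$, where $P$ is a polynomial matrix of degree at most $2e$ whose tuple of coefficients has height at most $B$. Every pure $t$-motive over $\bar k$ lies in such a class. Our main result is Theorem 4.6:

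**Theorem 1.3.** *There is an integer $n=n(q,r,e,B)$ such that:*

1. *For $M,M'\in\mathcal P(r,e,B)$, the $A$-module $\operatorname{Hom}(M,M')$ has a basis of matrices of degree at most $n$ in $t$.*
2. *If $M,M'\in\mathcal P(r,e,B)$ are isogenous, there is an isogeny between them whose matrix has degree at most $n$.*

*Moreover, up to isomorphism, $\mathcal P(r,e,B)$ contains finitely many members of each isogeny class, and its members have finitely many endomorphism rings.*

The motives are not assumed to be effective, uniformizable or semisimple. Purity cannot be dropped (Example 4.7). The proof does not give an explicit value of $n$.

In section 5 we return to Drinfeld modules, and give an application to $j$-invariants which are torsion points.

# 2 Preliminaries

We write $E=\mathbb F_q(t)$, $\hat A=\mathbb F_q[[t]]$, $\hat E=\mathbb F_q((t))$ and $\hat k=\mathbb F_q((\theta))$. A separable closure of a field $L$ is denoted by $L^s$. The *degree* of a vector or matrix over $L(t)$ is the largest degree in $t$ of its entries.

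## 2.1 Heights

If $x=(x_1,\dots,x_N)$ has coordinates in a finite extension $k'$ of $k$, its height is
$$h(x)=\frac1{[k':k]}\sum_v\deg(v)\,\max(0,-\operatorname{ord}_vx_1,\dots,-\operatorname{ord}_vx_N),$$
where $v$ runs through the places of $k'$. Given an absolute value, we put $\|x\|=\max(1,|x_1|,\dots,|x_N|)$.

Let $\mathcal Y$ be a normal integral projective scheme of dimension $d+1$ over $\mathbb F_q$, with a nonconstant morphism $\theta:\mathcal Y\to\mathbb P^1$. Put $F=\theta^*\mathcal O(1)$. A $\bar k$-point $y$ of the generic fibre has as closure a curve $\Gamma_y$. If $f:\mathcal Y\to\mathbb P^N$ is a morphism and $f(y)\in\mathbb A^N$, then
$$h(f(y))=\frac{f^*\mathcal O(1)\cdot\Gamma_y}{F\cdot\Gamma_y}.$$

The next lemma is Zhang's inequality [20] over function fields (see also [6]).

**Lemma 2.1.** *Let $H$ be a nef divisor on $\mathcal Y$ and let $B\geq 0$. If the points $y$ with $H\cdot\Gamma_y\le B\,(F\cdot\Gamma_y)$ are Zariski dense, then*
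$$H^{d+1}\le (d+1)\,B\,(H^d\cdot F).$$

*Proof.* Siu's criterion says that a difference $D_1-D_2$ of nef $\mathbb Q$-divisors is big if $D_1^{d+1}>(d+1)D_1^d\cdot D_2$. This is [9, Theorem 2.2.15], whose proof is valid in every characteristic. If the inequality of the lemma fails, then $H-B'F$ is big for some rational $B'>B$, so a multiple of it is effective. Every curve not contained in its support satisfies $H\cdot\Gamma\ge B'\,(F\cdot\Gamma)$. This contradicts the density. □

## 2.2 The category of $t$-motives

Let $L\supset k$ be a field. A *$t$-motive* of rank $r$ over $L$ is a module $M=L[t]^r$ with a semilinear map
$$\tau:M\to M[1/z],\qquad \tau(m)=\Phi\,\sigma(m),\qquad \Phi\in \mathrm{GL}_r(L[t,1/z]).$$
In particular $\det\Phi\in L^\times z^{\mathbb Z}$. The notion is due to Anderson [1].

A *morphism* $M\to M'$ is a matrix $f$ over $L[t]$ with $f\Phi=\Phi'\sigma(f)$. It is an *isogeny* if it is square and $\det f\ne0$. Tensor products, exterior powers and duals are obtained by the same operations on $\Phi$. Over $\bar L$ we have $\operatorname{Hom}(M,M')=(M^\vee\otimes M')^\tau$. The notation $M^\tau$ always refers to Tate classes over $\bar L$.

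A *submotive* is a direct summand $N$ of the module $M$ with $\tau(N)\subset N[1/z]$. Then $N$ and $M/N$ are $t$-motives. Kernels of morphisms are submotives. A nonzero $t$-motive is *simple* if it has no nonzero proper submotive.

**Lemma 2.2.**

1. *The $A$-module $M^\tau$ is free of rank at most $r$, and a basis of it is linearly independent over $\bar L[t]$.*
2. *It has a basis $m_1,\dots,m_s$ with $\deg\sum a_im_i=\max_i(\deg a_i+\deg m_i)$ for all $a_i\in A$. If $M^\tau$ contains $s$ independent elements of degree at most $n$, then $\deg m_i\le n$ for all $i$.*
3. *The determinant of an isogeny $f$ is a scalar multiple of some nonzero $a\in A$. Hence $af^{-1}$ is a morphism.*

*Proof.* 1. Suppose that Tate classes $m_i$, independent over $\mathbb F_q$, satisfy a shortest relation $\sum c_im_i=0$ over $\bar L$, with $c_1=1$. Applying $\tau$ and subtracting gives $c_i^q=c_i$ for all $i$, which is absurd. So $M^\tau\otimes_{\mathbb F_q}\bar L=M^\tau\otimes_A\bar L[t]$ injects into $\bar L[t]^r$, and the claim follows.

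2. Choose a basis for which $\sum\deg m_i$ is minimal. The leading coefficients of the $m_i$ are independent over $\mathbb F_q$, since a relation would allow us to lower the largest degree involved in it. This gives the formula. Each $m_i$ occurs in the expansion of one of the $s$ given elements, so $\deg m_i\le n$.

3. We have $\det f\cdot\det\Phi=\det\Phi'\cdot\sigma(\det f)$. Comparing degrees shows that $\det\Phi$ and $\det\Phi'$ involve the same power of $z$. So the monic polynomial proportional to $\det f$ is fixed by $\sigma$. □

By the last point, $\operatorname{End}(M)\otimes_AE$ is a division algebra when $M$ is simple.

## 2.3 Tate modules

Since $\theta\ne0$, we have $\Phi\in \mathrm{GL}_r(L[[t]])$. The Tate modules of $M$ are
$$T(M)=\{u\in L^s[[t]]^r: u=\Phi\,\sigma(u)\},\qquad V(M)=T(M)[1/t].$$
By Lang's theorem there is a matrix $\Psi\in \mathrm{GL}_r(L^s[[t]])$ with $\Psi=\Phi\,\sigma(\Psi)$. The columns of any such matrix form an $\hat A$-basis of the solutions in $\bar L[[t]]^r$. In particular, Tate classes are defined over $L^s$. The functor $V$ is exact, and $M^\tau\otimes_A\hat E$ is a subspace of $V(M)$ by Lemma 2.2.

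We use the Tate conjecture and the semisimplicity conjecture for $t$-motives. They are theorems of Taguchi [16], Tamagawa [18] and Stalder [15]. Both are proved in [15] in the generality below.

**Theorem 2.3.** *Let $M$ be a $t$-motive over a finitely generated extension $K$ of $k$.*

1. *The space of $\operatorname{Gal}(K^s/K)$-invariants of $V(M)$ is spanned by the Tate classes defined over $K$. In particular, $\operatorname{End}(M)\otimes_A\hat E$ is the algebra of Galois endomorphisms of $V(M)$.*
2. *If $M$ is simple, then $V(M)$ is a semisimple representation.*

## 2.4 Purity

Put $\Phi_n=\Phi\,\sigma(\Phi)\cdots\sigma^{n-1}(\Phi)$. We say that $M$ is *pure of weight $\mu$* if
$$\deg\det\Phi=r\mu\qquad\text{and}\qquad \deg\Phi_n\le\mu n+O(1).$$
This is the usual condition that $M$ be isoclinic at $t=\infty$. It does not depend on the basis or on the field of definition.

**Lemma 2.4.**

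1. *Nonzero submotives and quotients of a pure motive are pure of the same weight. Duals, tensor products and exterior powers of pure motives are pure, of the expected weights. A pure motive of nonzero weight has no nonzero Tate class.*

*Suppose that $M$ is pure of weight $0$. Then:*

2. *We have $\deg\Phi_n\le(r-1)\deg\Phi$ for all $n$.*
3. *If $\Phi\in \mathrm{GL}_r(L[t])$, then $M$ is generated over $L^s$ by its Tate classes.*
4. *In all cases, the Tate classes generate a submotive over $L^s$.*

*Proof.* 1. Suppose that $\Phi$ is block triangular. The bound on $\Phi_n$ shows that the determinant of a diagonal block of size $i$ has degree at most $i\mu$. These degrees add up to $r\mu$, so equality holds for each block. Cramer's rule gives $\deg\Phi_n^{-1}\le-\mu n+O(1)$. Tensor products and exterior powers are clear. For a nonzero Tate class $m$, the equations $m=\Phi_n\sigma^n(m)$ and $\sigma^n(m)=\Phi_n^{-1}m$ give $\mu\ge0$ and $\mu\le0$.

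2. Put $\Lambda_0=L[[1/t]]^r$ and $\Lambda_i=\sum_{n\le i}\Phi_n\Lambda_0$. By purity the union $\Lambda$ of the $\Lambda_i$ is a lattice, and it is stable under $\tau$. Consider the images of the $\Lambda_i$ in the $r$-dimensional space $\Lambda/t^{-1}\Lambda$. If one of them is stable under $\tau$, it equals all the later ones, so it is the whole space. Hence the first image is nonzero, and the images increase strictly until they fill the space. By Nakayama's lemma $\Lambda=\Lambda_{r-1}$. Since $\deg\Phi\geq 0$, this gives the bound.

3. The $L$-vector space $M\cap\Lambda$ is finite dimensional, contains the standard basis and is stable under $\tau$. The linearization of $\tau$ on it is injective, hence bijective. By Lang's theorem it is spanned over $L^s$ by fixed vectors.

4. Over $L^s$, the saturation $M_0$ of the span of the Tate classes is a submotive. Let $\Phi'$ be its matrix, and let $f$ be the matrix of a basis of $M^\tau$ in a basis of $M_0$. Then $\Phi'=f\sigma(f)^{-1}$. By Lemma 2.2(3), both $f$ and $\sigma(f)$ are invertible at $t=\theta$. So $\Phi'$ is invertible over $L^s[t]$, and point 3 applies to $M_0$. □

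# 3 Regular vectors in Tate modules

## 3.1 Expansions at $t=\theta$

Fix a series $\omega=\sum\omega_it^i\in k^s[[t]]$ with $\omega_0\ne0$ and $\sigma(\omega)=z\omega$. This is the series of Anderson and Thakur [2]. Given $M$, choose $j\ge1$ such that
$$\Theta=z^j\Phi^{-1}$$
is a polynomial matrix. For $u\in T(M)$, the vector $w=\omega^ju$ satisfies
$$\sigma(w)=\Theta w=z^j\omega^j\sigma(u).\tag{1}$$

**Lemma 3.1.** *Let $w=\sum w_it^i$ be a solution of $\sigma(w)=\Theta w$ over a valued field. If the coefficients of $\Theta$ have absolute value at most $\rho$, with $\rho\ge1$, then $|w_i|^q\le\rho^2$ for all $i$.*

*Proof.* Put $W_n=\max_{i\le n}|w_i|$. The equation gives $W_n^q\le\rho W_n$. Hence $W_n^q\le\rho^{q/(q-1)}\le\rho^2$. □

Let $C\supset k$ be a complete algebraically closed valued field with $|\theta|<1$. Let $\mathcal B\subset C[[t]]$ be the ring of series with bounded coefficients. Taylor expansion at $\theta$ embeds $\mathcal B$ in $C[[z]]$, and its fraction field in $C((z))$. In particular it gives an embedding $\hat E\to C[[z]]$.

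The next lemma is the de Rham comparison for $t$-motives (compare [7]). We include the short proof.

**Lemma 3.2.** *Let $M$ be a $t$-motive over $C$. Then $T(M)\subset\omega^{-j}\mathcal B^r$, and a basis of $T(M)$ is a basis of $C[[z]]^r$.*

*Proof.* Lemma 3.1 gives the inclusion, and also $\omega\in\mathcal B$. We have $\omega_0^{q-1}=-\theta$ and $\omega_i^q+\theta\omega_i=\omega_{i-1}$, so $|\omega_i|<1$ for all $i$. For $i\ge1$ it follows that $|\omega_i\theta^i|<|\theta|\le|\omega_0|$. Thus $\omega(\theta)\ne0$, and $\Psi$ has entries in $C[[z]]$.

Write $\det\Phi=cz^l$. The series $y=\omega^l\det\Psi$ satisfies $y=c\,\sigma(y)$, so it lies in $C^\times\hat A^\times$. Therefore $\det\Psi$ is a unit in $C[[z]]$. □

## 3.2 Regular vectors

Let $K$ be a finitely generated extension of $k$, and let $M$ be a $t$-motive over $K$. Define a $K^s[[z]]$-module of finite length by
$$Q(M)=\big(\Phi^{-1}K^s[[z]]^r+K^s[[z]]^r\big)\big/K^s[[z]]^r .$$
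It vanishes if and only if $\Phi^{-1}$ is a polynomial matrix. It is functorial in $M$, a morphism $f$ acting through $\sigma(f)$. It is also an $E$-vector space, because nonzero elements of $A$ are units in $K^s[[z]]$.

Let $\iota:K^s\to C_\iota$ be a $k$-embedding into a field $C_\iota$ as in section 3.1. By Lemma 3.2, we may define
$$\pi_\iota:V(M)\to Q(M)\otimes_{K^s}C_\iota,\qquad u\mapsto \Phi^{-1}\iota(u)=\sigma(\iota u)\bmod C_\iota[[z]]^r.$$
This map is $\hat E$-linear and commutes with morphisms. Its image spans the target over $C_\iota[[z]]$.

**Definition 3.3.** A set $\mathcal I$ of such embeddings is *sufficient* if it is stable under $\operatorname{Gal}(K^s/K)$ and the map
$$K^s\otimes_k\hat k\to\prod_{\iota\in\mathcal I}C_\iota$$
is injective. A vector $u\in V(M)$ is *regular* if $\pi_\iota(u)=0$ for all $\iota\in\mathcal I$.

Fix a sufficient set $\mathcal I$, and let $U(M)$ be the space of regular vectors. It is Galois stable, functorial in $M$, and contains $M^\tau\otimes\hat E$. For a submotive $N$ we have $U(N)=U(M)\cap V(N)$. Replacing $K$ by a finite separable extension changes neither the sufficiency of $\mathcal I$ nor the space $U(M)$.

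**Lemma 3.4.** *For every $K^s[[z]]$-module $Q$ of finite length, the natural map*
$$Q\otimes_E\hat E\to\prod_{\iota\in\mathcal I}Q\otimes_{K^s}C_\iota$$
*is injective.*

*Proof.* Both sides are exact in $Q$, so we may assume that $Q=K^s$, with $t$ acting as $\theta$. In that case it is the definition of sufficiency. □

## 3.3 Regular vectors and Tate classes

**Theorem 3.5.** *If $M$ is pure of weight $0$, then $U(M)=M^\tau\otimes_A\hat E$.*

*Proof.* We use induction on the rank, over all finite separable extensions of $K$. Let $M\neq0$.

*First case: $M^\tau=0$.* Let $S$ be a simple submotive and put $D=\operatorname{End}(S)\otimes_AE$. We first note that $Q(S)\ne0$. Otherwise the inverse of the matrix of $S$ would be polynomial. Its determinant is constant, since $S$ has weight $0$. Then $S$ would have nonzero Tate classes by Lemma 2.4(3).

By Theorem 2.3, the subrepresentation $U(S)$ is the image of a projector $\varepsilon\in D\otimes_E\hat E$. For each $\iota$, this projector kills $\pi_\iota(V(S))$. It acts $C_\iota[[z]]$-linearly, so it kills $Q(S)\otimes C_\iota$. By Lemma 3.4 it kills $Q(S)\otimes_E\hat E$. But $Q(S)$ is a nonzero module over the division algebra $D$, so it contains a copy of $D$. Hence $\varepsilon=0$, that is, $U(S)=0$.

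It follows that $U(M)$ injects into $U(M/S)$. By induction the latter is spanned by Tate classes, so an open subgroup of the Galois group acts trivially on $U(M)$. Theorem 2.3(1), over the corresponding extension of $K$, gives $U(M)=0$.

*Second case: $M^\tau\ne0$.* Let $M_0$ be the submotive generated by $M^\tau$. Let $N\subset M$ be the preimage of the submotive generated by $(M/M_0)^\tau$. Both exist by Lemma 2.4(4), and we may assume that all these Tate classes are defined over $K$. By induction applied to $M/M_0$, we have $U(M)=U(N)$. In a suitable basis, the matrix of $N$ is
$$\begin{pmatrix}I_a&c\\0&I_b\end{pmatrix},$$
where $a$ is the rank of $M_0$ and $c$ has entries in $K[t,1/z]$. Let $\bar c_1,\dots,\bar c_b\in Q(N)$ be the polar parts of the columns of $c$.

These polar parts are linearly independent over $E$. Indeed, a relation gives a nonzero $y\in A^b$ with $cy\in K[t]^a$. We can then solve $m-\sigma(m)=cy$ in $K^s[t]^a$, one coefficient at a time. The vector $(m,y)$ would be a Tate class outside $M_0$.

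Now let $u=(u',u'')\in U(N)$. We have $u''\in\hat E^b$, and $\pi_\iota(u)$ is the image of $-\sum_i\bar c_i\otimes u''_i$. By Lemma 3.4 this element of $Q(N)\otimes_E\hat E$ is zero. Hence $u''=0$, and $u\in V(M_0)=M^\tau\otimes\hat E$. □

# 4 Families of $t$-motives

A *family* of $t$-motives over a closed subvariety $X\subset\mathbb A^N_{\bar k}$ is a matrix
$$\Phi\in \mathrm{GL}_r(\mathcal O(X)[t,1/z]).$$
In sections 4.1 to 4.3, $X$ is irreducible of dimension $d\ge1$.

Choose $j$ and $\Theta$ as in section 3.1. We add the coefficients of $\Theta$ to the coordinates $x_1,\dots,x_N$ of $X$. This does not change which subsets of $X(\bar k)$ have bounded height. Choose a finite extension $k'$ of $k$ over which $X$ and $\Phi$ are defined, and let $R$ be the coordinate ring of $X$ over $k'$. It is geometrically integral. Let $K$ be its fraction field, $M_\eta$ the generic fibre over $K$, and $G=\operatorname{Gal}(K^s/K)$.

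## 4.1 Specialization

Let $\bar R$ be the integral closure of $R$ in $K^s$. For $u\in T(M_\eta)$, the equation $\sigma(u)=\Phi^{-1}u$ expresses the $q$-th powers of the coefficients of $u$ modulo $t^n$ as $R$-linear combinations of the same coefficients. These coefficients therefore generate a finite $R$-algebra, and $u\in\bar R[[t]]^r$. Moreover $\det\Psi(0)^{q-1}=\det\Phi(0)^{-1}$ is a unit, so $\Psi\in \mathrm{GL}_r(\bar R[[t]])$.

For each point $x\in X(\bar k)$, fix an extension $\tilde x:\bar R\to\bar k$ of $x:R\to\bar k$. Since $\tilde x(\Psi)$ is invertible, we get an isomorphism
$$\tilde x:T(M_\eta)\xrightarrow{\ \sim\ }T(M_x).$$
It sends Tate classes to Tate classes without increasing their degrees.

## 4.2 A sufficient set of embeddings

Let $\mathcal C$ be the smooth projective curve over $\mathbb F_q$ with function field $k'$. Let $\mathcal X$ be the normalization of the closure of $\operatorname{Spec}R$ in $\mathbb P^N\times\mathcal C$, and let $H_1$ be the pullback of $\mathcal O(1)$ from $\mathbb P^N$.

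The intersection number of $H_1^d$ with any closed fibre of $\mathcal X\to\mathcal C$ is positive. So, for each zero $v\in\mathcal C$ of $\theta$, we may choose a prime divisor $Z_v$ above $v$ with
$$H_1^d\cdot Z_v>0.$$
Let $K_v$ be the completion of $K$ for the absolute value $\exp(-\operatorname{ord}_{Z_v})$, and let $C_v$ be a completed algebraic closure of $K_v$. Let $\mathcal I$ be the set of all $K$-embeddings $K^s\to C_v$, for all zeros $v$ of $\theta$.

**Lemma 4.1.** *The set $\mathcal I$ is sufficient.*

*Proof.* We have $k'\otimes_k\hat k=\prod_vk'_v$. The ring $R\otimes_{k'}k'_v$ is a domain of dimension $d$. If its map to $K_v$ had a nonzero kernel, the image would generate a field containing $K$ and of transcendence degree less than $d$ over $k'_v$. This is impossible, because the residue field of $Z_v$ has transcendence degree $d$ over the finite residue field of $k'_v$. After localization, we find that $K\otimes_k\hat k$ injects into $\prod_vK_v$.

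For a finite separable extension $K'/K$, the algebra $K'\otimes_KK_v$ injects into the product of copies of $C_v$ indexed by the $K$-embeddings of $K'$. The lemma follows by taking the union over $K'$. □

## 4.3 Limits of Tate classes

The following proposition is the only place where the bound on the height is used.

**Proposition 4.2.** *Let $u\in T(M_\eta)$ and $B\ge0$. Suppose that, for every $n$, there is a Zariski dense set of points $x\in X(\bar k)$ with $h(x)\le B$ such that $\tilde x(u)$ is congruent modulo $t^n$ to an element of $T(M_x)\cap(M_x^\tau\otimes\hat E)$. Then $u$ is regular.*

*Proof.* Suppose that $\pi_\iota(u)\ne0$ for some $\iota:K^s\to C_v$. Put $w=\omega^ju$. By (1), and since $\omega(\theta)\ne0$, the vector $\sigma(\iota w)$ is not divisible by $z^j$. So there are a coordinate $\sum_i y_it^i$ of $w$ and an integer $0\le a<j$ such that
$$s=\sum_{i\ge0}\binom ia\iota(y_i)^q\,\theta^i\ne0 .$$
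Here $s$ is $\theta^a$ times the coefficient of $z^a$ in that coordinate of $\sigma(\iota w)$. Define elements of $\bar R$ by
$$s_n=\sum_{i<n}\binom iay_i^q\,\theta^i,\qquad g_n=\theta^{-n}s_n .$$

*Step 1: $g_n$ has bounded height at the special points.* Let $x$ be one of the points given for $n$. Let $u'$ be the element of $M_x^\tau\otimes\hat E$ congruent to $\tilde x(u)$, and let $\sum y_i't^i$ be the corresponding coordinate of $\tilde x(\omega)^ju'$. Then $\tilde x(y_i)=y_i'$ for $i<n$.

Consider any place of $\bar k$. By Lemma 3.1 we have $|y_i'|^q\le\|x\|^2$ for all $i$. If $|\theta|\ge1$, this gives $|\tilde x(g_n)|\le\|x\|^2$. If $|\theta|<1$, then $\sigma(u')$ has no pole at $\theta$, because it is an $\hat E$-linear combination of polynomial vectors. By (1), the full series $\sum_i\binom ia(y_i')^q\theta^i$ vanishes at this place. Thus
$$\tilde x(g_n)=-\sum_{i\ge n}\binom ia(y_i')^q\,\theta^{i-n},$$
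and again $|\tilde x(g_n)|\le\|x\|^2$. Summing over the places, we get
$$h(\tilde x(g_n))\le2B.\tag{2}$$

*Step 2: an upper bound for an intersection number.* Put $K_n=K(g_n)$, and view $\operatorname{Spec}R[g_n]$ as a subvariety of $X\times\mathbb A^1$. Let $\mathcal Y$ be the normalization of its closure in $\mathbb P^N\times\mathbb P^1\times\mathcal C$. It maps to $\mathcal X$ with degree $[K_n:K]$. On $\mathcal Y$ we have the nef divisors $H_1$ and $H_2=g_n^*\mathcal O(1)$. Put $H=H_1+H_2$.

The variety $\operatorname{Spec}R[g_n]$ is irreducible and finite over $X$, so the points $(x,\tilde x(g_n))$ are dense in it. By (2) their heights with respect to $H$ are at most $3B$. Lemma 2.1 gives
$$H_1^d\cdot H_2\le H^{d+1}\le 3B(d+1)\,(H^d\cdot F).$$

For every absolute value on $K^s$ which is trivial on $k$, Lemma 3.1 gives $|g_n|\le\|(x_1,\dots,x_N)\|^2$. Hence $3H_1-H$ is effective on the generic fibre of $\mathcal Y$. Since $H$ and $H_1$ are nef, it follows that $H^d\cdot F\le3^d\,H_1^d\cdot F$. By the projection formula,
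$$\frac{H_1^d\cdot H_2}{[K_n:K]}\le 3^{d+1}B(d+1)\,(H_1^d\cdot F)_{\mathcal X}.\tag{3}$$
The right hand side does not depend on $n$.

*Step 3: a lower bound.* Represent $H_2$ by the polar divisor of $g_n$. Each of its components has nonnegative intersection with $H_1^d$, so we may keep only those which dominate $Z_v$. The prime divisors of $\mathcal Y$ dominating $Z_v$ correspond to the extensions of $\operatorname{ord}_{Z_v}$ to $K_n$. An extension with ramification index $e'$ and residue degree $f'$ is induced by $e'f'$ embeddings of $K_n$ into $C_v$. The projection formula therefore gives
$$\frac{H_1^d\cdot H_2}{[K_n:K]}\ge(H_1^d\cdot Z_v)\int_G\log^+|\iota\gamma(g_n)|\,d\gamma,\tag{4}$$
where $d\gamma$ is the Haar probability measure.

Let $\rho=\|(x_1,\dots,x_N)\|$, computed in $K_v$. Choose $n_0$ with $\rho^2|\theta|^{n_0}<|s|$. Let $G_0\subset G$ be the stabilizer of $s_{n_0}$, which is an open subgroup. By Lemma 3.1, we have $|\iota\gamma(y_i)^q\theta^i|<|s|$ for all $\gamma\in G$ and $i\ge n_0$. Hence, for $\gamma\in G_0$ and $n\ge n_0$,
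$$|\iota\gamma(s_n)|=|\iota(s_{n_0})|=|s|,\qquad\text{so that}\qquad|\iota\gamma(g_n)|=|s|\,|\theta|^{-n}.$$
The integral in (4) thus tends to infinity with $n$, which contradicts (3). □

**Theorem 4.3.** *Suppose that $M_\eta$ is pure of weight $0$. For every $B$, the points $x\in X(\bar k)$ with $h(x)\le B$ and $\operatorname{rank}M_x^\tau>\operatorname{rank}M_\eta^\tau$ are not Zariski dense.*

*Proof.* There are no such points if $X$ is a point. Let $d\geq1$ and suppose that they are dense. Choose a complement $V'$ of $M_\eta^\tau\otimes\hat E$ in $V(M_\eta)$, and consider the compact set
$$\Sigma=V'\cap\big(T(M_\eta)\setminus tT(M_\eta)\big).$$
For each of the points $x$, a dimension count gives a vector $u_x\in\Sigma$ with $\tilde x(u_x)\in M_x^\tau\otimes\hat E$.

The set $\Sigma$ has finitely many classes modulo each $t^n$. Since $X$ is irreducible, any finite partition of a dense set has a dense part. Choosing the classes successively, we obtain $u\in\Sigma$ such that, for every $n$, the points $x$ with $u_x\equiv u\bmod t^n$ are dense.

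By Proposition 4.2, $u$ is regular. By Lemma 4.1 and Theorem 3.5, it lies in $M_\eta^\tau\otimes\hat E$. This is impossible, since $u$ is a nonzero vector of $V'$. □

As a first consequence, we get an irreducibility theorem for points of bounded height.

**Corollary 4.4.** *Suppose that $M_\eta$ is pure, of any weight, and simple over $\bar K$. For every $B$, the points $x$ with $h(x)\le B$ at which $M_x$ is not simple are not Zariski dense.*

*Proof.* Let $\mu$ be the weight. All fibres are pure of weight $\mu$, since degrees do not increase under specialization. Let $N\subset M_x$ be a submotive of rank $i$, with $0<i<r$. Then $i\mu\in\mathbb Z$, and $\bigwedge^iN$ is generated by a Tate class of the fibre at $x$ of the family with matrix $z^{-i\mu}\bigwedge^i\Phi$. This family is pure of weight $0$.

Apply Theorem 4.3 to these finitely many families. If $h(x)\le B$ and $x$ lies outside a proper closed subset, a nonzero multiple of this Tate class is the specialization of a generic Tate class $m$. The map $y\mapsto y\wedge m$ is a morphism from $M_\eta$ to the motive with matrix $z^{-i\mu}\bigwedge^{i+1}\Phi$. Its rank can be computed on Tate modules, so it does not change under specialization. Its kernel is therefore a submotive of rank $i$ over $\bar K$, which is a contradiction. □

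## 4.4 The main result

**Proposition 4.5.** *Let $M$ be a family over any affine variety $X/\bar k$, and let $B\ge0$. There is an integer $n$ with the following property. If $h(x)\le B$ and $M_x$ is pure of weight $0$, then $M_x^\tau$ has a basis of degree at most $n$.*

*Proof.* By noetherian induction, it is enough to treat the case where $X$ is irreducible and the points in question are dense, and to find a bound outside a proper closed subset. We may assume that $\dim X\ge1$.

By Lemma 2.4(2), at these points every $\Phi_l$ has degree at most $(r-1)\deg\Phi$, where $\deg\Phi$ is computed at the generic point. For each $l$ this is a closed condition. So it holds at the generic point, and $M_\eta$ is pure of weight $0$.

Let $n$ bound the degrees of a basis of $M_\eta^\tau$. By section 4.1, this basis specializes at every point $x$ to independent Tate classes of degree at most $n$. By Theorem 4.3, these classes have full rank in $M_x^\tau$ when $h(x)\le B$ and $x$ lies outside a proper closed subset. We conclude by Lemma 2.2(2). □

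**Theorem 4.6.** *Fix $r$, $e$ and $B$. There is an integer $n$ such that:*

1. *For $M,M'\in\mathcal P(r,e,B)$, the module $\operatorname{Hom}(M,M')$ has a basis of degree at most $n$.*
2. *Isogenous members of $\mathcal P(r,e,B)$ are related by an isogeny whose matrix has degree at most $n$.*

*Moreover:*

3. *Each isogeny class meets $\mathcal P(r,e,B)$ in finitely many isomorphism classes.*
4. *The $A$-algebras $\operatorname{End}(M)$, for $M\in\mathcal P(r,e,B)$, form finitely many isomorphism classes.*

*Proof.* 1. Fix the rank and an integer $0\le l\le2er$. The pairs $(P,c)$, where $P$ is a polynomial matrix of degree at most $2e$ and $c$ is a scalar with $c\det P=z^l$, form an affine variety. It carries the family $z^{-e}P$. Since $c^{-1}$ is a coefficient of $\det P$, we have $h(c)\le rB$ for the members of $\mathcal P(r,e,B)$. So these members are fibres of bounded height in finitely many families.

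Apply Proposition 4.5 to the family $M^\vee\otimes M'$ on each product of two of these varieties. This settles the case where $M$ and $M'$ have the same weight. In the other case $\operatorname{Hom}(M,M')=0$, by Lemma 2.4(1).

2. Let $f_1,\dots,f_s$ be a basis as in point 1. The polynomial $\det(\sum X_if_i)$ is nonzero and has degree at most $r$ in the $X_i$. There are $q^r>r$ elements of $A$ of degree less than $r$, so it does not vanish at some tuple of such elements. It is then enough to replace $n$ by $n+r$.

3. Fix $M\in\mathcal P(r,e,B)$. Any isogenous member $M'$ has an isogeny $f:M'\to M$ with $\deg\det f\le rn$. By Lemma 2.2(3), we have $aM\subset f(M')$ for a nonzero $a\in A$ of degree at most $rn$. There are finitely many such $a$.

Since $z$ is invertible modulo $a$, the map $\tau$ is a semilinear bijection of the finite dimensional $\bar k$-vector space $M/aM$. The subspace $f(M')/aM$ is stable under $\tau$, and it determines $M'$ up to isomorphism. By Lang's theorem every stable subspace is spanned by fixed vectors, and the fixed vectors form a finite set.

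4. Take a basis of $\operatorname{End}(M)$ as in Lemma 2.2(2). Its elements have degrees between $0$ and $n$, and their products have degree at most $2n$. By the formula in that lemma, the structure constants are elements of $A$ of degree at most $2n$. There are finitely many of these. □

**Example 4.7.** Purity is needed. Consider the family over $\mathbb A^1$ with matrix
$$\Phi=\begin{pmatrix}z^{-1}&xz^{-1}\\0&1\end{pmatrix}.$$
A Tate class of $M_x$ is a pair $(m,a)$ with $a\in A$ and $zm-\sigma(m)=ax$. If $a=0$, then $m=0$.

Let $\chi_t(y)=\theta y+y^q$ be the Carlitz module. The map $\sum y_it^i\mapsto\sum\chi_{t^i}(y_i)$ identifies the cokernel of $z-\sigma$ on $\bar k[t]$ with $\bar k$. So the equation can be solved if and only if $\chi_a(x)=0$. If $x$ has order $t^n$, then $M_x^\tau\ne0$, and all its nonzero elements have degree at least $n$. But all torsion points of $\chi$ have height at most $1/(q-1)$.

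# 5 A particular case: Drinfeld modules

## 5.1 The isogeny theorem

Let $\phi$ be a Drinfeld module of rank $r$ over $\bar k$, normalized as in the introduction. Its motive $M(\phi)=\bar k\{\tau\}$ has the basis $1,\tau,\dots,\tau^{r-1}$ over $\bar k[t]$. In this basis $\Phi$ is the companion matrix with last column
$$(z,-g_1,\dots,-g_{r-1}).$$
By [1], the motive $M(\phi)$ is pure of weight $1/r$, and the contravariant functor $\phi\mapsto M(\phi)$ is fully faithful. An isogeny $f$ of Drinfeld modules has degree $q^{\deg\det M(f)}$.

If $h(\phi)\le B$, then $M(\phi)\in\mathcal P(r,1,B+2)$. Theorem 4.6 therefore gives:

**Theorem 5.1.** *Consider the Drinfeld modules of rank $r$ over $\bar k$ with $h(\phi)\le B$. Any two of them which are isogenous are related by an isogeny whose degree is bounded in terms of $q$, $r$ and $B$. Up to isomorphism, each isogeny class contains finitely many of them, and they have finitely many endomorphism rings.*

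## 5.2 Torsion $j$-invariants

In rank two, $\phi$ is determined by $j=g_1^{q+1}$, and $h(j)=(q+1)h(\phi)$.

**Corollary 5.2.** *Let $\psi$ be a Drinfeld module over $\bar k$. There are only finitely many pairs $(j,j')$ of distinct torsion points of $\psi$ which are the $j$-invariants of isogenous Drinfeld modules of rank two.*

*Proof.* The torsion points of $\psi$ have bounded height, since they are preperiodic for the polynomial $\psi_t$. An isogeny of minimal degree in rank two has cyclic kernel. So, by Theorem 5.1, all the pairs lie on the images in $\mathbb A^2$ of finitely many modular curves $Y_0(\mathfrak n)$ with $\mathfrak n\ne A$.

Scanlon [14] proved that an irreducible subvariety of $\mathbb G_a^2$ with a dense set of $\psi$-torsion points is a translate of an algebraic subgroup. If one of our curves contained infinitely many pairs, it would therefore be isomorphic to $\mathbb A^1$. But its normalization is $Y_0(\mathfrak n)$, which has at least two cusps (see [5]). □
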